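\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\under}{\trianglelefteq}

\title{Reeb flows and circle actions of atoroidal manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a Reeb flow on a closed atoroidal $3$--manifold is product covered, or that its periods are bounded in each free homotopy class. We prove that the fundamental group acts faithfully on the circle. If the manifold is hyperbolic and the contact structure has zero Euler class, the group is left-orderable. It follows that every Reeb flow on the Weeks manifold has either a contractible closed orbit or infinitely many closed orbits in one free homotopy class.

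\smallskip
\noindent\textsc{R\'esum\'e.}
Si un flot de Reeb sur une vari\'et\'e close atoro\"{\i}dale de dimension trois se rel\`eve en un flot produit, ou si ses p\'eriodes sont born\'ees dans chaque classe d'homotopie libre, alors le groupe fondamental agit fid\`element sur le cercle.
\end{abstract}

\maketitle

\section{Introduction}

This article shows that a Reeb flow which is well behaved in the universal cover forces the fundamental group to act on the circle.

\begin{theorem}\label{main}
Let $\alpha$ be a contact form on a closed, connected, atoroidal $3$--manifold $V$. Assume that one of the following conditions holds:
\begin{itemize}
\item[(A)] the Reeb flow is \emph{product covered}: its lift to the universal cover is conjugate to the flow of vertical translations of $\R^2\times\R$;
\item[(B)] in each free homotopy class, the periods of the closed Reeb orbits, simple or not, are bounded.
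\end{itemize}
Then $\pi_1(V)$ acts faithfully on the circle by orientation-preserving homeomorphisms.
\end{theorem}

When $V$ is hyperbolic and $\xi=\ker\alpha$ has zero Euler class, we show moreover that $\pi_1(V)$ is left-orderable (Theorem~\ref{euler}). The same is true of every integer homology sphere, atoroidal or not, that carries such a form (Corollary~\ref{zhs}).

Each of the two conditions implies that $\alpha$ is \emph{hypertight}, meaning that no closed Reeb orbit is contractible. Condition (A) holds if the lift of $\alpha$ is isomorphic to the standard form $dz+x\,dy$ on $\R^3$. For a nondegenerate form, (B) says that the complex of cylindrical contact homology is finitely generated in each free homotopy class.

Bourgeois and Colin \cite{BC} used contact homology to distinguish infinitely many hypertight structures on each irreducible toroidal manifold. On atoroidal manifolds, hypertight forms have been obtained from taut foliations \cite{Zu}, and contact homology has been studied by means of open books \cite{CH}. In the opposite direction, Hofer \cite{Ho} proved that a closed manifold with a hypertight form has $\pi_2=0$ and is not covered by $S^3$. This puts no restriction on hyperbolic manifolds, whereas Theorem~\ref{main} does. For instance, the group of the Weeks manifold has no faithful circle action \cite{CD}.

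\begin{corollary}\label{weeks}
Let $V$ be a closed hyperbolic $3$--manifold whose group has no faithful circle action, such as the Weeks manifold. Every Reeb flow on $V$ has a contractible closed orbit, or has infinitely many geometrically distinct closed orbits in a single free homotopy class. No Reeb flow on $V$ is product covered.
\end{corollary}

Here we have used that distinct positive powers of a nontrivial element of $\pi_1(V)$ are never conjugate.

Circle actions were previously known for taut foliations, by work of Thurston and Calegari--Dunfield \cite{CD}, for pseudo-Anosov flows \cite{CD,Fe}, and for quasigeodesic flows \cite{Ca2}. Flows of the last two kinds are product covered. Their circles are built by ordering the ends of disjoint \emph{closed} unbounded subsets of the orbit plane; see also \cite{Fra,Bo}. We assume neither hyperbolicity of the flow nor any metric estimate on its orbits, and no such family is given. We replace the Reeb flow by a pseudo-Anosov flow in which one-pronged singularities are allowed. In its orbit plane, stable leaves may accumulate on themselves and on each other. The two main steps are to find unbounded leaves far out in this plane, and to order them in spite of the accumulation.

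We have not been able to prove Theorem~\ref{main} for all hypertight forms. The point where more is needed is identified at the end of Section~\ref{general}.

Manifolds are oriented and flows are smooth unless stated otherwise. We write $G=\pi_1(V)$. A countable group embeds in $\mathrm{Homeo}^+(S^1)$ if and only if it is \emph{circularly orderable}, and this is the case if it acts faithfully on a linearly or circularly ordered set \cite{Ca1}. We use the following criteria, valid for $V$ closed and irreducible:
\begin{itemize}
\item[(O1)] if $G$ has a nontrivial left-orderable quotient, it is left-orderable \cite{BRW};
\item[(O2)] if $G$ has an infinite circularly orderable quotient, it is circularly orderable \cite[Section 3]{BaC}.
\end{itemize}

\section{Construction of a pseudo-Anosov model}\label{model}

In this section $V$ is hyperbolic with $b_1(V)=0$, and the Reeb flow $\varphi$ satisfies (A) or (B). The remaining cases of Theorem~\ref{main} are left to Section~\ref{special}.

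A \emph{Birkhoff section} is an immersed compact surface $S$ whose boundary covers a link $L$ of closed orbits, whose interior is embedded in $V\setminus L$ and transverse to the flow, and which meets every orbit segment of some fixed duration $T_0$. Our starting point is a theorem of Cristofaro-Gardiner and Edtmair.

\begin{theorem}[\cite{CE}]\label{birkhoff}
Every Reeb flow on a closed $3$--manifold has a Birkhoff section.
\end{theorem}

Let $N$ be the compact manifold obtained by blowing up $V$ along $L$. The flow extends to $N$, tangent to the boundary, and $S$ lifts to $N$. Let $\eta$ be a closed $1$--form on $N$ dual to $S$. The lifts of $S$ to the corresponding cyclic cover are compact. Hence the integral of $\eta$ along an orbit segment of duration $T$ is at least $T/T_0-C$, for a constant $C$. This holds in the interior of $N$, and on the boundary by continuity. The average of $\eta$ under the flow over a long time is therefore positive on the flow, and defines a transverse fibration $N\to S^1$. We take its fiber $\Sigma$ connected, and write $h$ for the return map. The return time lies between two positive constants, and $\chi(\Sigma)<0$ because $V$ is hyperbolic.

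Let $h'$ be the Nielsen--Thurston form of $h$. It cuts $N$ along tori into mapping tori of annuli, of periodic maps and of pseudo-Anosov maps. We recall a classical consequence of Nielsen theory; see \cite{JG}.
\begin{itemize}
\item[(N)] In a periodic or pseudo-Anosov piece, each closed orbit of the suspension of $h'$ has a multiple which is freely homotopic in $N$ to a closed orbit of $\varphi$. For a nonsingular interior orbit of a pseudo-Anosov piece, every multiple has this property.
\end{itemize}

\begin{lemma}\label{root}
There is a pseudo-Anosov piece $N_0$ with a Dehn filling $V_0$ homeomorphic to $V$, such that $\pi_1(N_0)\to\pi_1(V_0)$ is identified with $\pi_1(N_0)\to G$.
\end{lemma}

\begin{proof}
Write $V$ as the union of the pieces of $N$ and of solid tori around $L$. Each torus of this decomposition is compressible in the irreducible manifold $V$. It therefore bounds either a solid torus or a knot exterior contained in a ball. Call such a side \emph{small}. The image in $G$ of the group of a small side is that of its boundary. As $G$ is not abelian, only one side is small. Orient each edge of the dual tree away from its small side, and let $N_0$ be a sink. All components of $V\setminus N_0$ are small, so $\pi_1(N_0)\to G$ is onto.

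Suppose that one of these components is not a solid torus. It is then a knot exterior $E$ inside a ball $B$, and can be replaced by a solid torus in such a way that $B$ remains a ball. This changes neither the homeomorphism type of $V$ nor the map $\pi_1(V\setminus E)\to G$. The other components are still small, since $\pi_1(N_0)\to G$ is still onto. After finitely many replacements we obtain $V_0$. A Seifert manifold has no hyperbolic filling, so $N_0$ is a pseudo-Anosov piece.
\end{proof}

Let $\Sigma_0$ be a component of $\Sigma\cap N_0$. Collapse its boundary circles to marked points, to get a closed surface $F$. The first return of $h'$ induces a pseudo-Anosov map $f$ of $F$, which may have one-pronged singularities at the marked points. Marked points and singularities are called \emph{special}, as are their orbits. Let $\psi$ be the suspension flow on $N_0$ of the map $f$ blown up at the marked points.

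Choose a Markov partition of $f$ whose rectangles have their sides on separatrices of special points, and contain no special point in their interiors \cite{FLP}. Let $\widehat N_0$ be the cover of $N_0$ with group $G$. We define a directed graph $\GG$. Its vertices are the lifts of the rectangles to $\widehat N_0$. There is one edge from $v$ to $w$ for each strip of $v$ whose first return crosses $w$. The group $G$ acts freely on $\GG$, and the quotient is finite and strongly connected.

Paths in $\GG$ are always directed. The \emph{box} of $v$ is the closure of the union of the first-return segments issuing from its interior. The boxes form a locally finite cover of $\widehat N_0$ by compact sets. A nonspecial orbit coded by a bi-infinite path lies in the union of the boxes of that path.

\begin{lemma}\label{finite}
There are only finitely many paths between any two vertices of $\GG$. In particular $\GG$ has no cycle.
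\end{lemma}

\begin{proof}
Otherwise there are arbitrarily long paths $p_k$ from a vertex $v$ to a vertex $w$.

\emph{Assume (B).} Choose a path $q$ from $w$ to a translate $gv$, such that every orbit following $q$ passes through the interior of some rectangle. The path $p_kq$ codes a nonspecial closed orbit of $\psi$ in the class of $g$. By (N), this orbit is freely homotopic in $N$ to a closed orbit of $\varphi$. The intersection numbers of these orbits with $\Sigma$ tend to infinity, and so do their periods. This contradicts (B).

\emph{Assume (A).} The image of $\pi_1(\Sigma_0)$ in $G$ is normal with cyclic quotient. It has finite index because $b_1(V)=0$, so it is not free. The kernel of $\pi_1(\Sigma_0)\to G$ is thus a nontrivial normal subgroup, and it contains a nonperipheral loop $a$.

Represent $a$ by a geodesic for the singular flat metric of $f$, allowed to pass through the marked points. None of its segments is stable or unstable. For $j$ large, the curve $a^+=f^j(a)$ therefore contains a straight arc, free of special points, joining the two stable sides of some rectangle. Likewise $a^-=f^{-j}(a)$ contains such an arc joining the two unstable sides of some rectangle. Choose lifts $v'$ and $w'$ of these two rectangles, with paths from $v'$ to $v$ and from $w$ to $w'$.

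Fix smooth representatives $b^\pm$ of $a^\pm$ in the interior of $\Sigma_0$. They are contractible in $V$. The chosen arcs in $v'$ and $w'$ therefore determine \emph{closed} lifts $\widehat b^{\pm}$ of these curves to the universal cover $\widetilde V$.

A path of length $n$ from $v'$ to $w'$ gives an orbit segment of $\psi$ from the first arc to the second. At its endpoint $f^n(a^+)$ meets $a^-$, transversally if $n$ is large. Lift this configuration to the universal cover of $N$. Two flat geodesics crossing transversally at a regular point have linked endpoints on the circle at infinity of $\Sigma_0$ (see \cite[Section 2]{DLR}), and hence on that of $\Sigma$. They remain linked when $h'$ is replaced by $h$ and $a^\pm$ by $b^\pm$. So an orbit segment of the lift of $\varphi$ runs from $\widehat b^+$ to $\widehat b^-$ and makes at least $n$ returns. Since $n$ can be arbitrarily large and these two curves are compact, this contradicts (A).
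\end{proof}

\begin{corollary}\label{plane}
After a time change, $\psi$ induces a continuous flow on $V_0$ whose lift to $\widetilde V_0$ has a plane $\OO$ as its orbit space. The group $G$ acts on $\OO$ cocompactly and preserves its orientation. The stable foliation of $f$ induces a $G$--invariant foliation on the open set of nonspecial orbits.
\end{corollary}

\begin{proof}
An orbit segment in $\widehat N_0$ can be approximated by segments that avoid the sides of the rectangles, and these define paths in $\GG$. By Lemma~\ref{finite}, the segments with both ends in a given compact set have bounded duration. In other words, the flow on $\widehat N_0$ is proper.

In particular, the closed orbits of $\psi$ on $\partial N_0$ are not contractible in $V_0$, so their slopes are not the filling slopes. On each boundary torus, the flow therefore has a meridian as a global section. After a time change it permutes the circles of a foliation by meridians. Collapsing these circles, as in Fried's surgery \cite{Fr2}, gives a flow on $V_0$. It has a local transverse disk at each point. Along the cores, such disks are obtained by collapsing small transverse annuli.

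The lifted flow is still proper. So $\OO$ is a Hausdorff surface and $\widetilde V_0\to\OO$ is an $\R$--bundle. As $\widetilde V_0$ is contractible, $\OO$ is a plane. The set of nonspecial orbits is the quotient of the lifted fibers, minus their special points, by the return map. It inherits the stable foliation. The assertions about $G$ hold because $V_0$ is compact and oriented.
\end{proof}

\section{Proof of Theorem 1.1}

A \emph{leaf} is a leaf of the foliation of Corollary~\ref{plane}, so that each open separatrix counts as a leaf. A subset of $\OO$ is \emph{unbounded} if it lies in no compact set. Section~\ref{distant} produces unbounded leaves arbitrarily far out. Section~\ref{ordering} orders such leaves, and Section~\ref{limit} turns this order into an action of $G$. The assumptions of Section~\ref{model} remain in force until Section~\ref{special}.

\subsection{Distant leaves}\label{distant}

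The \emph{future} of a set $E$ of vertices consists of $E$ and of all vertices that can be reached from $E$ by a path. Its \emph{past} $P(E)$ is defined symmetrically. A set $A$ of vertices is \emph{almost invariant} if $gA$ and $A$ differ by a finite set for each $g\in G$.

\begin{lemma}\label{generate}
For each vertex $v$, the elements $s$ such that $sv\in P(v)$ generate $G$.
\end{lemma}

\begin{proof}
Suppose that two lifted rectangles share an arc of a stable side. A sufficiently distant backward image of this arc meets the interior of a rectangle, which is then in the past of both. Similarly, two rectangles sharing an unstable arc have a common vertex in their futures. The rectangles of one component of the lifted fiber thus lie in one connected component of $\GG$. Since $\widehat N_0$ is connected, so is $\GG$. The fundamental group of $\GG/G$ therefore surjects onto $G$. It is generated by directed loops, because $\GG/G$ is strongly connected.
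\end{proof}

\begin{lemma}\label{ends}
The future of a nonempty finite set $E$ is not almost invariant, and neither is its past.
\end{lemma}

\begin{proof}
Suppose that the future $A$ is almost invariant. Take $v\in E$ and a nontrivial path from $v$ to a translate $sv$. The vertices $s^nv$ are distinct, and belong to $A$ for $n\geq0$. As $G$ has one end, $A\cap Gv$ is finite or cofinite in $Gv$, so it is cofinite. Then $s^{-n}v\in A$ for all large $n$. This gives arbitrarily long paths from $E$ to $v$, contrary to Lemma~\ref{finite}. The argument for the past is the same.
\end{proof}

\begin{proposition}\label{leaves}
Every compact subset of $\OO$ is disjoint from some unbounded leaf.
\end{proposition}

\begin{proof}
Let $\gamma$ be an infinite path, with vertices $v_0,v_1,\dots$. The points of $v_n$ that follow $\gamma$ from time $n$ on form a stable segment $\sigma_n$ crossing $v_n$. The projections of the $\sigma_n$ to $\OO$ increase with $n$. Let $Y(\gamma)$ be their union. Each orbit in $Y(\gamma)$ is coded by a bi-infinite path that eventually coincides with $\gamma$.

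Apart from at most one special point, $Y(\gamma)$ consists of one or two entire leaves. Indeed, whenever the arcs $f^{-n}\sigma_n$ grow at one end, they grow by a length bounded below. If one end stops growing, the forward orbit of that endpoint stays in the unstable sides of the partition, so the endpoint is special. Finally, no stable arc joins two special points.

With a nonempty compact set $K\subset\OO$ we associate a finite set of vertices $E(K)$ as follows. Choose a compact subset of $\widetilde V_0$ projecting onto $K$, and take the vertices whose boxes meet it. A nonspecial orbit coded by a path that avoids $E(K)$ does not belong to $K$.

\emph{Step 1: there is a path $\gamma$ such that the leaves in $Y(\gamma)$ miss $K$.}
Let $A$ be the future of $E(K)$, and suppose that every infinite path meets $A$. A path that enters $A$ stays there. By K\"onig's lemma, the future of each vertex then contains only finitely many vertices outside $A$. So $gA\setminus A$ is finite for all $g$, which contradicts Lemma~\ref{ends}. Hence some $\gamma$ avoids $A$. Every path that merges into $\gamma$ avoids $E(K)$, as required.

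\emph{Step 2: every set $Y(\gamma)$ is unbounded.}
Suppose that $Y(\gamma)$ lies in a compact set $K'$, and put $E=E(K')$. Call a vertex $u$ \emph{good} if some infinite path from $u$ avoids $E$ and eventually coincides with $\gamma$.

Let $u$ be good. By Lemma~\ref{finite}, there is an integer $m$ greater than the length of every path from $E$ to $u$. We claim that every path of length $m$ ending at $u$ meets $E$. If one did not, none of its backward extensions would either. Continued forward into $\gamma$, these extensions would code an arc of $Y(\gamma)$ whose nonspecial points lie outside $K'$. This proves the claim.

It follows that $P(u)$ and $P(E\cap P(u))$ differ by a finite set. Up to finite sets, the good vertices therefore have at most $k=2^{|E|}$ different pasts.

Choose a vertex $v$ such that $\gamma$ passes through infinitely many translates $g_iv$. By Lemmas \ref{generate} and \ref{ends}, there is an element $s$ with $sv\in P(v)$ and $P(v)\setminus P(sv)$ infinite. Fix a path passing successively through $s^kv,\dots,sv,v$. For large $i$, its translate by $g_i$ avoids $E$, and so does the part of $\gamma$ after $g_iv$. The $k+1$ vertices $g_is^jv$, $0\leq j\leq k$, are then good. Any two of their pasts differ by an infinite set, which is a contradiction.

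For the path of Step 1, one of the leaves in $Y(\gamma)$ is therefore unbounded.
\end{proof}

\subsection{Ordering the leaves}\label{ordering}

Identify $\OO$ with $\R^2$, with polar coordinates $(r,\theta)$. Let $H=[1,\infty)\times\R$ be the universal cover of $\{r\geq1\}$. A \emph{strand} is a leaf of the lifted foliation that lies over an unbounded leaf contained in $\{r>2\}$. Its \emph{depth} is the infimum of $r$ on it.

For a strand $\ell$, let $W(\ell)$ be the component of $H\setminus\overline\ell$ that contains $\partial H$. A leaf that meets the closure of another leaf is contained in that closure. Every strand $m$ is therefore either contained in $W(\ell)$ or disjoint from it. In the second case we write $m\under\ell$. As $W(\ell)$ is open and connected,
\[
m\under\ell\quad\Longleftrightarrow\quad W(\ell)\subset W(m).
\]
Thus $\under$ is a preorder. Two strands that are not comparable for it are called \emph{independent}.

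Let $C\subset\OO$ be a Jordan curve enclosing a large disk. Its preimage in $H$ is a line $\widetilde C$, ordered by the counterclockwise orientation of $C$. Let $x$ be a point of a strand $m$, lying between $\partial H$ and $\widetilde C$. An \emph{exit} of $(m,x)$ is the endpoint of a path in $m$ that starts at $x$ and meets $\widetilde C$ only at its end. Exits exist because $r$ is unbounded on $m$.

\begin{lemma}\label{exit}
Let $m$ and $\ell$ be independent. After exchanging them if necessary, the following holds. Given $x\in m$ and $y\in\ell$, if $C$ encloses a large enough disk, then every exit of $(m,x)$ precedes every exit of $(\ell,y)$.
\end{lemma}

In this situation we write $m<\ell$.

\begin{proof}
Choose a path $\mu$ in $W(\ell)$ from $\partial H$ to $x$, and a path $\lambda$ in $W(m)$ from $\partial H$ to $y$. Take them in general position, with distinct initial points. Let $C$ enclose their projections. Continue $\mu$ along $m$ to an exit, and $\lambda$ along $\ell$ to an exit.

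The two resulting paths cross the strip between $\partial H$ and $\widetilde C$, and they meet only in $\mu\cap\lambda$. Their endpoints are thus in the same order as their initial points if and only if the intersection number $\mu\cdot\lambda$ is even. This criterion involves neither $C$ nor the choice of exits. The outcome does not depend on $x$ and $y$ either, since two points of a strand have the same exits once $C$ is large enough.
\end{proof}

\begin{lemma}\label{side}
Suppose that $\ell\under\ell'$, and that $m$ is independent of both. Then $m<\ell$ if and only if $m<\ell'$.
\end{lemma}

\begin{proof}
Choose $\mu$ in $W(\ell')\subset W(\ell)$, so that it serves for both pairs. Choose $y\in\ell$ and $\lambda\subset W(m)$ as above. Follow $\lambda$ backward from $y$ until it first meets $\overline{\ell'}$. This happens because $y\notin W(\ell')$, and the part traversed stays outside $W(\ell')$. In particular, that part misses $\mu$.

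Adding a short segment, we get a path $\delta$ in $W(m)\setminus\mu$ from $y$ to a point of $\ell'$. The path $\lambda\delta$ serves for $\ell'$. It has the same initial point as $\lambda$, and the same intersection number with $\mu$. The criterion in the previous proof concludes.
\end{proof}

Write $m\preceq\ell$ if $m\under\ell$ or $m<\ell$.

\begin{corollary}\label{total}
The relation $\preceq$ is a total preorder on the set of strands. Two strands $m$ and $\ell$ are equivalent for it exactly when $W(m)=W(\ell)$.
\end{corollary}

\begin{proof}
Only transitivity needs an argument. As the relation is total, it suffices to show that in a cycle $\ell_1\preceq\ell_2\preceq\ell_3\preceq\ell_1$ all three relations are of type $\under$. They cannot all be of type $<$, since exits on a common line are linearly ordered. Lemma~\ref{side} excludes the case where exactly one is of type $\under$. If two are of type $\under$, the third pair is comparable for $\under$, so the third relation is of that type too.
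\end{proof}

\subsection{Passing to the group}\label{limit}

Each $g\in G$ lifts to a map defined on a half-plane $\{r\geq R\}\subset H$. The germs at $r=\infty$ of all these lifts form a central extension
\[
1\longrightarrow\langle z\rangle\longrightarrow\widetilde G\longrightarrow G\longrightarrow1,
\]
where $z$ is the deck translation. Its class is the Euler class of the action on the plane; see \cite{Ca1}.

\begin{lemma}\label{invariance}
Let $\tilde g\in\widetilde G$. For all strands $m$ and $\ell$ of large enough depth, we have $\tilde g(H\setminus W(\ell))=H\setminus W(\tilde g\ell)$, and $m\preceq\ell$ if and only if $\tilde gm\preceq\tilde g\ell$.
\end{lemma}

\begin{proof}
For large $R$, the map $\tilde g$ is a homeomorphism from $\{r\geq R\}$ onto the closed region beyond the line $J=\tilde g(\{r=R\})$. The function $r$ is bounded on $J$. If $\ell$ is deep enough, $W(\ell)$ consists of the strip $\{r\leq R\}$ and of the points that can be joined to $\{r=R\}$ in $\{r\geq R\}\setminus\overline\ell$. The set $W(\tilde g\ell)$ has the same description with $J$ in place of $\{r=R\}$. This proves the first assertion, and shows that $\tilde g$ respects $\under$.

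The map $g$ sends large Jordan curves to large Jordan curves and preserves their orientation. Its lift sends exits to exits, so it respects $<$ as well.
\end{proof}

By Proposition~\ref{leaves}, there are strands $\ell_n$ whose depths tend to infinity. Fix a nonprincipal ultrafilter $\omega$ on the positive integers, and set
\[
\tilde g\preceq\tilde g'\quad\text{if}\quad \tilde g\ell_n\preceq\tilde g'\ell_n\ \text{ for $\omega$--almost every } n.
\]
By Corollary~\ref{total} and Lemma~\ref{invariance}, this is a left-invariant total preorder on $\widetilde G$. The elements equivalent to $1$ form a subgroup $\widetilde G_0$, and $\widetilde G$ acts on the totally ordered set $\Omega=\widetilde G/\widetilde G_0$. Let $G_0$ be the image of $\widetilde G_0$ in $G$.

\begin{lemma}\label{index}
The subgroup $G_0$ has infinite index in $G$.
\end{lemma}

\begin{proof}
Otherwise $G_0$ is finitely generated, and $G_0K=\OO$ for some compact set $K$. Lift a finite generating set of $G_0$ to $\widetilde G_0$. For $\omega$--almost every $n$, each of these lifts preserves $H\setminus W(\ell_n)$. The projection of this set to $\OO$ is then nonempty and $G_0$--invariant, so it meets $K$. But on this set $r$ is at least the depth of $\ell_n$, which is impossible for large $n$.
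\end{proof}

The element $z$ is central and the action on $\Omega$ is transitive. After replacing $z$ by its inverse if necessary, we therefore have $zx\geq x$ for all $x\in\Omega$. Declare $x$ and $y$ equivalent if $z^{-k}x\leq y\leq z^kx$ for some $k\geq0$. The equivalence classes are intervals. The group $G$ permutes them transitively and preserves their order.

If there is more than one class, $G$ has a nontrivial left-orderable quotient, and (O1) applies. If there is only one, then $\Omega/\langle z\rangle=G/G_0$ carries a $G$--invariant circular order. This set is infinite by Lemma~\ref{index}, and (O2) applies. In both cases $G$ is circularly orderable. This proves Theorem~\ref{main} for hyperbolic rational homology spheres.

\subsection{Two special cases}\label{special}

Now let $V$ be any manifold as in Theorem~\ref{main}. The form $\alpha$ is hypertight. By \cite{Ho} and geometrization, $V$ is irreducible with infinite fundamental group, and it is hyperbolic or Seifert fibered. If $b_1(V)>0$, then $G$ is left-orderable by (O1). If $V$ is Seifert fibered, its infinite group is circularly orderable by \cite{BaC}. The proof of Theorem~\ref{main} is complete.

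\section{Generalizations}\label{general}

The extension $\widetilde G$ is determined by the contact structure. This gives a criterion for left-orderability.

\begin{theorem}\label{euler}
Let $V$ be a closed hyperbolic $3$--manifold, and let $\alpha$ be a contact form on $V$ satisfying {\rm(A)} or {\rm(B)}. If the Euler class of $\xi=\ker\alpha$ vanishes in $H^2(V;\Z)$, then $\pi_1(V)$ is left-orderable. More generally, every finite cover on which this class vanishes has a left-orderable group.
\end{theorem}

\begin{proof}
Conditions (A) and (B) pass to finite covers, so it is enough to prove the first assertion. By (O1) we may assume $b_1(V)=0$, and use the constructions above. The closed orbits of $\psi$ on $\partial N_0$ are not contractible in $V$. Hence no component of $V\setminus N_0$ lies in a ball, and $V_0=V$.

Let $U$ be one of these components, which is a solid torus. Let $u$ be the generator of $H^1(U;\Z)$ that is positive on the closed orbits of $\psi$ in $\partial U$. We claim that $u$ is positive on the closed orbits of every periodic or pseudo-Anosov piece in $U$, and on the Reeb orbits in $L\cap U$.

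A loop in $U$ on which $u$ vanishes is contractible. By (N) and hypertightness, $u$ vanishes on none of the orbits in question. Its sign is constant on each piece. For a periodic piece this is clear. If both signs occurred in a pseudo-Anosov piece, a suitable concatenation of loops in its Markov graph would give a closed orbit with $u=0$.

It remains to see that the sign does not change across a torus $T$, which is either a reducing torus or a component of $\partial N$. Let $d_1,d_2\in H_1(T;\R)$ be the directions of the flows of the two adjacent pieces. If $T\subset\partial N$, we take for $d_2$ the asymptotic direction of $\varphi$ on $T$. On this direction $u$ has the same sign as on the corresponding component of $L$.

Suppose that $u(d_1)$ and $u(d_2)$ have opposite signs. Then $u$ vanishes on an integral class $d$ strictly between $d_1$ and $d_2$. In the cover of $N$ associated with $\pi_1(T)$, the Nielsen compactification of a fiber is a closed annulus. The class $d$ determines a lift of a positive power of $h$ to this annulus, and this lift turns the two boundary circles in opposite directions. The form $h^*\alpha-\alpha$ is exact on $\Sigma$, so by Stokes' formula no essential simple closed curve is disjoint from its image. The Poincar\'e--Birkhoff theorem, in its version for maps with this intersection property \cite{Frk,Gu}, gives a closed Reeb orbit in the class $d$. This orbit is contractible in $V$, a contradiction. The claim follows.

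We now compare Euler classes. On $N$, the bundle $\xi$ is isomorphic to the tangent bundle of the fibers. Near $L$, it is isomorphic to the tangent bundle of the meridian disks. It has a normal section along every torus of the decomposition. Each piece of $U$, including the solid tori around $L$, thus has a relative Euler class, which we regard as a class $e_j$ in $H_1$. The thickened tori contribute zero.

By the claim and Fried's criterion \cite{Fr1}, the flow on each remaining piece has a cross section $F_j$ dual to $u$, and $u(e_j)=\chi(F_j)$. The corresponding fibrations fit together into a fibration of $U$ by disks. Hence $\sum u(e_j)=1$. The relative Euler class of $\xi$ on $U$ is therefore the class of the core, oriented by $u$.

The normal bundle of $\psi$ has the same relative class on $U$, since the core is a closed orbit of $\psi$ with this orientation. The two bundles agree on $N_0$, so they have the same Euler class on $V$. On the other hand, the projection $\widetilde V\to\OO$ defines a section of the flat bundle $(\widetilde V\times\OO)/G$. Its vertical tangent bundle along this section is the normal bundle of $\psi$. The class of the extension $\widetilde G$ is thus $e(\xi)$, up to sign.

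If $e(\xi)=0$, the extension splits and $G$ acts on the ordered set $\Omega$. By Lemma~\ref{index}, it does not fix the base point. We conclude by (O1).
\end{proof}

\begin{corollary}\label{zhs}
An integer homology $3$--sphere carrying a contact form that satisfies {\rm(A)} or {\rm(B)} has a left-orderable fundamental group.
\end{corollary}

\begin{proof}
By \cite{Ho}, the manifold is irreducible and its group is infinite. If it is hyperbolic, Theorem~\ref{euler} applies. Otherwise it is Seifert fibered or toroidal, and the conclusion is known by \cite{BRW} and \cite{BGH} respectively.
\end{proof}

For hyperbolic $V$, the proof of Theorem~\ref{main} uses the contact condition only through Theorem~\ref{birkhoff}. It therefore establishes the following statement.

\begin{theorem}\label{flows}
Let $\varphi$ be a smooth nonsingular flow with a Birkhoff section on a closed oriented hyperbolic $3$--manifold $V$. If $\varphi$ is product covered, or if its periods are bounded in each free homotopy class, then $\pi_1(V)$ acts faithfully on the circle.
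\end{theorem}

Apart from implying hypertightness, conditions (A) and (B) serve only to prove Lemma~\ref{finite}. For an arbitrary hypertight form, (N) still shows that $\GG$ has no cycle. However, two vertices might be joined by infinitely many paths, and the orbit space would then fail to be Hausdorff. Our argument does not cover this situation, and we do not know whether Theorem~\ref{main} holds in it.

\end{document}
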